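\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Undecidability for simple modules]{Undecidability for simple modules over the second Weyl algebra and for simple weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
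We prove that no algorithm decides whether a finitely presented module over the second complex Weyl algebra is simple, and that no algorithm lists the simple modules. Thus Block's classification for the first Weyl algebra has no effective analogue for any other Weyl algebra. The same holds for every non-solvable finite dimensional Lie algebra other than the direct sum of $\sl_2$ and an abelian algebra. It holds even for simple weight modules over simple Lie algebras of rank at least three and over conformal Galilei algebras with $l\ge\frac32$. The proof expresses the length of a module through the largest antichain of integer points on a plane curve, and shows that the size of this antichain is not computable.
\end{abstract}
\maketitle

\noindent{\bf 2020 Math. Subj. Class.:} 17B10, 16S32, 03D35, 11U05

\section{Introduction and description of results}\label{s1}

Block's description \cite{B} of all simple modules over the first Weyl algebra and over $\sl_2$ is the model for many classification problems in Lie theory. Conformal Galilei algebras are a natural next case. L\"u, Mazorchuk and Zhao \cite{LMZ} classified their simple weight modules having a nonzero finite dimensional weight space. They also used an oscillator homomorphism to construct simple modules from simple modules over Heisenberg algebras, and recorded the classification of the latter, in dimension greater than three, as an open problem. This is the classification problem for simple modules over the Weyl algebras $A_n$, $n\ge2$. We show that it has no effective solution for any such $n$. We then show the same for simple weight modules with unrestricted multiplicities.

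The symbols $\Z_+$ and $\N$ stand for the nonnegative and the positive integers. All algebras and modules are complex. For $l\in\frac12\N$, the conformal Galilei algebra $\g^{(l)}$ is the semidirect product of $\sl_2$ and its simple module of dimension $2l+1$. For $l\in\N-\frac12$ it has a central extension $\tg^{(l)}$ whose radical is a Heisenberg algebra. For a smooth affine variety $X$ we write $\cO(X)$ and $D(X)$ for the algebras of regular functions and of differential operators.

Let $A$ be a Weyl algebra or the enveloping algebra of a finite dimensional Lie algebra. Let $\Bbbk\subset\C$ be the algebraic closure of a finitely generated field containing the structure constants. One can compute in $\Bbbk$, so a finite presentation of an $A$-module with coefficients in $\Bbbk$ can be the input or the output of an algorithm. We say that a class $\cC$ of simple $A$-modules has an {\em effective classification} if, for each such $\Bbbk$, some algorithm produces a list of presentations over $\Bbbk$ of modules in $\cC$ which includes, up to isomorphism, every module in $\cC$ that has a presentation over $\Bbbk$. The list may be infinite and may contain repetitions, so this is a weak requirement. It is met whenever membership in $\cC$ is decidable.

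Let us recall what is known. For $A_1$, composition series can be computed \cite{Ts}. Simple holonomic $A_2$-modules are described in \cite{BO}. Stafford \cite{S} discovered that there are non-holonomic ones, and geometric constructions of such modules were developed in \cite{BeL,C,P}. For reductive Lie algebras, Mathieu \cite{Mt} classified the simple weight modules with finite multiplicities. Arbitrary multiplicities were treated by Bavula and Lu \cite{BL1,BL2} for $\g^{(1)}$ and $\tg^{(1/2)}$, and very recently by Grantcharov, Hartwig and Nguyen \cite{GHN} for $\sl_3$.

In the negative direction, Hilbert's tenth problem gives undecidable questions about solutions of linear partial differential equations \cite{DL,AP}. Those reductions use one independent variable for each unknown of a Diophantine equation, and so say nothing about $A_2$. Our first result places any number of unknowns in two variables.

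\begin{theorem}\label{t1}
Let $\tau\in\C$ be transcendental. From any $Q\in\Z[y_1,\dots,y_\nu]$ one can compute a finite presentation, with coefficients in $\Q(\tau)$, of an $A_2$-module which is simple if and only if $Q$ has no zero in $\Z_+^\nu$. Consequently, for every $n\ge2$, simplicity of finitely presented $A_n$-modules is undecidable, and simple $A_n$-modules have no effective classification.
\end{theorem}

Homomorphisms similar to the oscillator homomorphism of \cite{LMZ} carry this over to Lie algebras.

\begin{theorem}\label{t2}
Let $\g$ be a finite dimensional Lie algebra. Simple $\g$-modules have no effective classification in each of the following cases:
\begin{enumerate}[$($i$)$]
\item $\g$ is not solvable and is not the direct sum of $\sl_2$ and an abelian algebra;
\item $\g$ is solvable and algebraic, and has a coadjoint orbit of dimension at least four.
\end{enumerate}
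\end{theorem}

This covers all conformal Galilei algebras, including the Schr\"odinger algebra $\tg^{(1/2)}$, and also $\sl_2\oplus\sl_2$. The only non-solvable algebras it leaves out are those covered by Block's theorem.

\begin{theorem}\label{t3}
Simple weight $\g$-modules have no effective classification in each of the following cases:
\begin{enumerate}[$($i$)$]
\item $\g$ is $\g^{(l)}$ or $\tg^{(l)}$ with $l\ge\frac32$;
\item $\g$ is a simple Lie algebra of rank at least three.
\end{enumerate}
\end{theorem}

In (i), weights are taken with respect to a Cartan subalgebra of $\sl_2$, as in \cite{LMZ}. Thus the results of \cite{BL1,BL2} have no effective extension to any larger $l$, and those of \cite{GHN} have none to any $\sl_n$ with $n\ge4$. In particular, any criterion for simplicity of weight modules over these algebras must involve an undecidable condition.

All three theorems rest on a combinatorial invariant of plane curves. Order $\Z_+^2$ by
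\[
(i,j)\preceq(i',j')\quad\Longleftrightarrow\quad i+j\le i'+j'\ \text{ and }\ i+2j\le i'+2j'.
\]
For $F\in\Z[i,j]$, let $Z(F)$ be its set of zeros in $\Z_+^2$, and let $w(F)$ be the supremum of the sizes of antichains in $Z(F)$. We call $F$ {\em admissible} if $F\ge0$ on $\Z_+^2$, the number $w(F)$ is finite, and $i\ge3w(F)$ for all $(i,j)\in Z(F)$.

\begin{theorem}\label{t4}
From any $Q\in\Z[y_1,\dots,y_\nu]$ one can compute $\kappa\in\N$ and an admissible $F$ such that $w(F)=\kappa$ if $Q$ has a zero in $\Z_+^\nu$, and $w(F)=\kappa-1$ otherwise.
\end{theorem}

Write $A_2=\C[x,y]\langle\p_x,\p_y\rangle$, and let $\delta=A_2/(A_2x+A_2y)$ be the simple module supported at the origin.

\begin{theorem}\label{t5}
Let $\tau$ be transcendental. For every admissible $F$ there is an explicit $P\in A_2$, with coefficients in $\Q(\tau)$, such that $A_2/A_2P$ has a simple socle with quotient $\delta^{\oplus w(F)}$.
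\end{theorem}

Section~\ref{s2} contains the proof of Theorem~\ref{t4}, and Section~\ref{s3} those of Theorems~\ref{t5} and~\ref{t1}. Theorems~\ref{t2} and~\ref{t3} are proved in Sections~\ref{s4} and~\ref{s5}. We use standard facts on $D$-modules from \cite{HTT}. We use the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma} in the following form: the set of integer polynomials without zeros in nonnegative integers is not recursively enumerable.

\section{Antichains of integer points}\label{s2}

In this section $\{r\}$ denotes the fractional part of a real number $r$. All implied constants, and all bounds hidden in the word ``large'', can be computed from $Q$.

\subsection{Coding by fractional parts}\label{s2.1}

We first store the unknowns as digits of one integer. The device for evaluating $Q$ is that of Matiyasevich and Robinson \cite{MR}.

\begin{lemma}\label{l6}
From $Q$ one can compute $R_1,\dots,R_s\in\Z[a,b^{\pm1}]$ such that, for every large integer $b$, the system
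\begin{equation}\label{e1}
\{R_i(a,b)\}<\tfrac12,\qquad i=1,\dots,s,
\end{equation}
has a solution $a\in\Z$ if and only if $Q$ has a zero in $\{0,\dots,b-1\}^\nu$.
\end{lemma}

\begin{proof}
Write $1-2Q^2=\sum_\mu q_\mu y^\mu$, and let $\gamma\ge1$ bound the degree of this polynomial. Put $z=b^{\gamma+1}$ and $n_i=(\gamma+1)^{i-1}$.

For integers $1\le u\le v/2$, the residue of $a$ modulo $v$ is less than $u$ if and only if $\{a/v\}<\frac12$ and $\{(u-1-a)/v\}<\frac12$. We impose these conditions for $(u,v)=(1,z)$ and for $(u,v)=(bz^{n_i},z^{n_{i+1}})$, $1\le i\le\nu$. Together they say that
\begin{equation}\label{e2}
a\equiv y_1z^{n_1}+\dots+y_\nu z^{n_\nu}\pmod{z^{n_{\nu+1}}}\quad\text{with }0\le y_i<b.
\end{equation}

Expand $(1+\sum y_iz^{n_i})^\gamma=\sum_{|\mu|\le\gamma}m_\mu y^\mu z^{\mu\cdot n}$. The exponents $\mu\cdot n=\sum\mu_in_i$ are distinct and smaller than $n_{\nu+1}$, and each $m_\mu$ divides $\gamma!$. As the last polynomial take
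\[
R_s=(1+a)^\gamma\sum_\mu\frac{\gamma!\,q_\mu}{m_\mu}z^{-1-\mu\cdot n}.
\]
Assume \eqref{e2}. Modulo $\Z$, the number $R_s$ is a Laurent polynomial in $z$ with coefficients of size $O(b^\gamma)$, and the coefficient of $z^{-1}$ is $\gamma!(1-2Q(y)^2)$. Hence
\[
R_s\equiv z^{-1}\big(\gamma!(1-2Q(y)^2)+O(b^{-1})\big)\pmod\Z.
\]
The right hand side is $O(b^{-1})$. It is positive if $Q(y)=0$ and negative otherwise.
\end{proof}

Fix $J\in\N$ with $b^JR_i\in\Z[a,b]$ for all $i$, and let $h$ bound the degrees of the $R_i$ in $a$. The system \eqref{e1} depends only on $a$ modulo $b^J$.

\subsection{Fractional powers}\label{s2.2}

Next we read all the $R_i$ off rational powers of a single integer.

\begin{lemma}\label{l7}
One can compute a monic $p\in\Q[b]$ of odd degree $n\ge J+2$, an even $q\in\N$ with $p(qu)\in\Z[u]$, and odd integers $e_1,\dots,e_s$ with
\[
(h+1)n<e_i<(h+2)n,\qquad e_{i+1}\ge e_i+J+2,
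\]
such that, for all large $b\in q\N$ and all integers $a$ with $|a|\le3b^J$,
\begin{equation}\label{e3}
(p(b)+a)^{e_i/n}\equiv2R_i(a,b)+b^{-J-1}+O(b^{-J-2})\pmod{2\Z}.
\end{equation}
\end{lemma}

\begin{proof}
List the terms with a negative power of $b$ in all the polynomials $2R_i+b^{-J-1}$. The term with label $\omega$ is $r_\omega a^{k_\omega}b^{-j_\omega}$ and belongs to the index $i_\omega$. Choose real algebraic numbers $\rho_1<\dots<\rho_s$ in $(h+1,h+2)$, and $w_{\omega,m}\in(0,1)$ for $1\le m\le h+2$, such that
\[
k_\omega+\sum_mw_{\omega,m}=\rho_{i_\omega}\quad\text{for all }\omega.
\]
We can do this so that $1$, the $\rho_i$, and the $w_{\omega,m}$ with $m\le h+1$ are linearly independent over $\Q$. Then the displayed relations are the only ways to write some $\rho_i$ as a $\Z_+$-linear combination of $1$ and the $w_{\omega,m}$. Indeed, in such a combination the coefficient of $w_{\omega,m}$ must be independent of $m$. Comparison of the coefficients of $\rho_1,\dots,\rho_s$ then shows that exactly one $\omega$ occurs, and that it occurs once.

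For a large odd $n$, choose odd integers $e_i=n\rho_i+O(1)$ and integers $n_{\omega,m}=nw_{\omega,m}+O(1)$ with
\[
nk_\omega+\sum_mn_{\omega,m}=e_{i_\omega}+j_\omega.
\]
Put $p(b)=b^n+\sum c_{\omega,m}b^{n-n_{\omega,m}}$, where the $c_{\omega,m}\in\Q$ are still to be chosen. Then
\[
(p(b)+a)^{e_i/n}=b^{e_i}\sum_{v\ge0}\binom{e_i/n}{v}\Big(ab^{-n}+\sum c_{\omega,m}b^{-n_{\omega,m}}\Big)^v.
\]
Let $\varepsilon=\min w_{\omega,m}$. The expression in parentheses is $O(b^{-\varepsilon n/2})$. So, with an error $O(b^{-n})$, we may stop the series at $v_0=\lceil2(h+3)/\varepsilon\rceil$, which does not depend on $n$.

Expand the remaining sum into monomials in $a$ and the $c_{\omega,m}$. Each $\omega$ with $i_\omega=i$ contributes
\[
\binom{e_i/n}{k_\omega+h+2}\frac{(k_\omega+h+2)!}{k_\omega!}\Big(\prod_mc_{\omega,m}\Big)a^{k_\omega}b^{-j_\omega}.
\]
Since $e_i/n\notin\Z$, we can choose the $c_{\omega,m}$ so that its coefficient is $r_\omega$. In every other monomial the exponent of $b$ has absolute value at least $\varepsilon'n$, where $\varepsilon'>0$ does not depend on $n$. The monomials with negative exponent are $O(b^{Jv_0-\varepsilon'n})$, which is $O(b^{-J-2})$ once $n$ is large. Those with positive exponent are even integers once $q$ is sufficiently divisible. As $p(0)=0$, we can also arrange that $p(qu)\in\Z[u]$.
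\end{proof}

Put $t=p(b)+a$. Since $R_i(a,b)\in b^{-J}\Z$, formula \eqref{e3} has the following consequence for large $b$:
\begin{equation}\label{e4}
\operatorname{dist}(t^{e_i/n},\Z)\ge\tfrac12b^{-J-1},\qquad
\lfloor t^{e_i/n}\rfloor\text{ is even}\iff\{R_i(a,b)\}<\tfrac12.
\end{equation}

\subsection{Proof of Theorem~\ref{t4}}\label{s2.3}

Let $N\ge2h+6$ be a large odd multiple of $e_1\cdots e_s$, let $N_i=Nn/e_i$, and let $c\ge2$ be an integer. Put $\kappa=s+2$. Consider the plane curves parametrized by
\begin{align*}
\Gamma_0(u)&=\big((p(qu)-(qu)^J)^N+u,\ (p(qu)+2(qu)^J)^N+cu\big),\\
\Gamma_i(u)&=\big((2u)^{N_i}+u,\ (2u+1)^{N_i}+cu\big),\qquad1\le i\le s,\\
\Gamma_{s+1}(u)&=\big(u^N+u,\ u^N+cu\big).
\end{align*}
We denote the coordinates by $(\alpha,\beta)$.

\begin{lemma}\label{l8}
One can choose $N$ and $c$ so that every integer point with large $\alpha$ on one of these curves corresponds to a large parameter $u\in\N$.
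\end{lemma}

\begin{proof}
There are finitely many fields between $\Q(\alpha(u))$ and $\Q(u)$, and a field containing $\beta(u)$ for two values of $c$ contains $u$. So we can find $c$ for which all the parametrizations are birational. Then, outside a computable finite set, rational points have rational parameters.

In each case $\alpha=G(u)^{N'}+u$, where $G\in\Z[u]$ is nonconstant and independent of $N$, and $N'$ is $N$ or $N_i$. Suppose that $\alpha\in\Z$ and $v(u)<0$ for the valuation $v$ at some prime. Then $N'v(G(u))=v(u)$, and hence $v(u)\le-N'$. Let $\lambda$ be the valuation of the leading coefficient of $G$. For large $N$ we have $N'>\lambda+1$ at all primes. This gives $v(G(u))\le\lambda+v(u)<v(u)/N'$, a contradiction. Thus $u\in\Z$. Finally, $\alpha(u)$ has odd degree and positive leading coefficient.
\end{proof}

We consider only points with large $\alpha$ and order them componentwise. On each curve they form a chain, and they satisfy $\alpha<\beta$ and $\beta/\alpha\to1$. Identify a point with the interval $[\alpha,\beta]$. Two points are incomparable exactly when one interval lies in the interior of the other.

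Write $\alpha\sim b^{nN}$. The length of an interval, divided by $\alpha$, is of order $b^{J-n}$ on $\Gamma_0$ and of order $b^{-e_i}$ on $\Gamma_i$, $1\le i\le s$. The gaps between consecutive intervals on $\Gamma_i$ have the same order as their lengths. Hence there are always arbitrarily distant antichains of size $\kappa-1$, formed by nested intervals on $\Gamma_0,\dots,\Gamma_s$. The terms $u$ and $cu$ in the parametrizations have relative size $O(b^{-(h+4)n})$.

Suppose that there is an antichain of size $\kappa$. It has one point on each curve. Let $u_0,\dots,u_s,t$ be the parameters, and put $b=qu_0$ and $a=t-p(b)$. All the intervals meet the last one. Taking roots, we find that $|a|\le3b^J$ and that $t^{e_i/n}$ is within $O(b^{-2n})$ of $[2u_i,2u_i+1]$. By \eqref{e4}, the system \eqref{e1} holds, so $Q$ has a zero.

Conversely, suppose that $Q$ has a zero. For any large $b=qu_0$ there is a solution of \eqref{e1} with $0\le a<b^J$. Put $t=p(b)+a$ and $u_i=\frac12\lfloor t^{e_i/n}\rfloor$. Then $t^N$ lies in the intervals $\Gamma_0(u_0),\dots,\Gamma_s(u_s)$. Its relative distance from the endpoints is at least of order $b^{J-n}$ for the first, and of order $b^{-e_i-J-1}$ for the others, by \eqref{e4}. In each case this is much greater than the relative length of the next interval. So these intervals and $\Gamma_{s+1}(t)$ are strictly nested, and we get arbitrarily distant antichains of size $\kappa$.

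Now use the coordinates $i=2\alpha-\beta-T$ and $j=\beta-\alpha$ on $\Z^2$, where $T\in\N$ is large. Then $i+j=\alpha-T$ and $i+2j=\beta-T$, so the componentwise order becomes $\preceq$. The quadrant $i,j\ge0$ contains only points with $\alpha\ge T$, and it contains all points with sufficiently large parameter. On each curve, $2\alpha-\beta$ is a polynomial in $u$ of degree greater than one, so its values have density zero. Hence we can choose $T$ so that no integer point of the curves in this quadrant has $i<3\kappa$. Let $F$ be the square of the product of integral equations of the curves. This proves Theorem~\ref{t4}.

\section{Modules of prescribed length}\label{s3}

Fix an admissible $F$ and put $w=w(F)$.

\subsection{A planar network}\label{s3.1}

The module $\delta$ has the basis $v_{i,j}=\p_x^i\p_y^j$, where $(i,j)\in\Z_+^2$. The operator
\[
P_0=F(-\p_xx,-\p_yy)-x^2\p_y+y\p_x
\]
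acts by
\[
P_0v_{i,j}=F(i,j)v_{i,j}-i(i-1)v_{i-2,j+1}-jv_{i+1,j-1}.
\]
Call $\ell=2i+3j$ the {\em level} of $(i,j)$. The last two terms lower it by one.

The next lemma combines the sign argument of Lindstr\"om, Gessel and Viennot \cite{Li,GV} with Dilworth's theorem \cite{Di}: a finite poset without antichains of size $w+1$ is a union of $w$ chains.

\begin{lemma}\label{l9}
The kernel of $P_0$ on $\delta$ has dimension at most $w$.
\end{lemma}

\begin{proof}
In the coordinates $(\ell,j)$, the set $\Z_+^2$ is given by $j\equiv\ell\pmod2$ and $0\le j\le\ell/3$. Two points are comparable if and only if $|j-j'|\le|\ell-\ell'|$. By admissibility, points of $Z(F)$ satisfy $j\le\ell/3-2w$. In particular, $P_0$ is bijective on the span of the levels below $6w$. So it suffices to show, for each $L>6w$, that the matrix of $P_0$ on the levels $6w\le\ell\le L$ has corank at most $w$.

By a {\em path} we mean a function $j(\ell)$ on these levels with $j(\ell)\equiv\ell\pmod2$ and $|j(\ell+1)-j(\ell)|=1$. Maxima and minima of paths are paths. We claim that $w$ disjoint paths in $\Z_+^2$ cover all points of $Z(F)$ of level at most $L$.

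Split these points into $w$ chains. A chain lies on the path which is the maximum of $\ell\bmod2$ and of the functions $j'-|\ell-\ell'|$ for $(\ell',j')$ in the chain. This path is bounded by $\max(1,\ell/3-2w)$. Sorting the values at each level gives paths $j_1\le\dots\le j_w$. Put $j'_1=j_1$ and $j'_{a+1}=\max(j_{a+1},j'_a+2)$. The new paths are disjoint and satisfy $0\le j'_a\le\ell/3$. They cover the old ones. Indeed, at a given level let $c\le a$ be maximal with $j'_c=j_c$. Then $j'_c,\dots,j'_a$ is a progression with difference two, and $j'_c\le j_a\le j'_a$. This proves the claim.

Delete from our matrix the rows indexed by the endpoints of these paths at level $L$, and the columns indexed by their endpoints at level $6w$. The terms in the expansion of the resulting determinant correspond to systems of $w$ disjoint paths in $\Z_+^2$ with these endpoints. Such a term is, up to the sign of a permutation, the product of the $w(L-6w)$ negative entries along the paths and of the values of $F$ at all points off the paths.

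Disjoint paths cannot cross, so the matching of the endpoints is always the same. After each path is closed up, the permutation consists of $w$ cycles of length $L-6w+1$. Since $F\ge0$, all nonzero terms therefore have the same sign. The system constructed above gives a nonzero term.
\end{proof}

\subsection{A perturbation}\label{s3.2}

We now add terms which remove all proper quotients not supported at the origin. The use of a vector field without invariant curves follows \cite{BeL,C}.

Let $X\subset\C^2$ be a principal open set containing $o=(0,0)$ and $o'=(1,0)$. Put $D=D(X)$ and $K=\C(x,y)$. Consider the following data on $X$:
\begin{enumerate}[$($a$)$]
\item vector fields $\zeta,\eta$ which are linearly independent over $K$, vanish to order at least two at $o$ and $o'$, and have no other common zero; we assume that $\zeta$ is not tangent to any algebraic curve in $X$, so that, in particular, its zeros are isolated;
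\item functions $\chi,g\in\cO(X)$ with $\chi(o)=g(o)=1$ and $g(o')\ne0$, where $\chi$ vanishes at $o'$ to order greater than $\ord P_0$;
\item an operator $\Theta\in D$ of order at most two whose coefficients vanish to order at least four at $o$ and $o'$;
\item an integer $d\ge\ord P_0+3$.
\end{enumerate}
Let $\tau$ be transcendental over a field of definition of these data, and put
\begin{equation}\label{e5}
P=\chi(\tau P_0-1)+g+\Theta+\zeta^d+\eta^{d-1},\qquad M=D/DP.
\end{equation}

\begin{lemma}\label{l10}
We have $\dim\operatorname{Hom}_D(M,\delta)=w$.
\end{lemma}

\begin{proof}
This space is the kernel of $P$ on $\delta$. Each of $x,y,\zeta,\eta,\Theta$ sends $v_{i,j}$ to a combination of basis vectors with indices strictly below $(i,j)$ for $\preceq$. So $Pv_{i,j}$ is $\tau F(i,j)v_{i,j}$ plus such a combination.

Take an antichain $E\subset Z(F)$ of size $w$, and let $\Omega$ be the finite set of points lying weakly below some point of $E$. Then $P$ maps the span of $\Omega$ into the span of $\Omega\setminus E$. Hence its kernel has dimension at least $w$.

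On the span of the levels up to $L$, the matrix of $\tau^{-1}P$ is a polynomial in $\tau^{-1}$ with constant term $\chi P_0$. Since $\tau$ is transcendental, its rank is at least that of $\chi P_0$. As $\chi$ is bijective on $\delta$, Lemma~\ref{l9} gives the opposite inequality.
\end{proof}

\begin{proposition}\label{p11}
The module $M$ is torsion free over $\cO(X)$. It has a simple socle $S$, and $M/S\cong\delta^{\oplus w}$.
\end{proposition}

\begin{proof}
For the order filtration, $\operatorname{gr}M=\cO(T^*X)/(\sigma(\zeta)^d)$, where $\sigma$ denotes the symbol. Since $\zeta$ has isolated zeros, $\sigma(\zeta)$ is irreducible. So $M$ is torsion free, and its characteristic variety is the irreducible threefold $\sigma(\zeta)=0$.

Let $M'\subset M$ be a nonzero submodule and put $N=M/M'$. We claim that $N$ is a direct sum of copies of $\delta$.

Filter $K\otimes_{\cO(X)}D$ by giving $K$, $\zeta$ and $\eta$ the degrees $0$, $d-1$ and $d$. The associated graded algebra is the polynomial ring $K[\bar\zeta,\bar\eta]$. Operators of order at most $d-2$ have degree at most $d(d-2)$, so the leading term of $P$ is $\bar\zeta^d+\bar\eta^{d-1}$. This polynomial is irreducible. Thus $\operatorname{gr}(K\otimes M)$ is a one dimensional domain, and its nonzero ideals have finite codimension. As $K\otimes M'\ne0$, it follows that $\dim_KK\otimes N<\infty$.

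The characteristic variety of $N$ is therefore a proper closed subset of that of $M$, and $N$ is holonomic. The components of its characteristic variety are conormal varieties on which $\sigma(\zeta)$ vanishes. By (a), each is the zero section or the fibre over a zero of $\zeta$. So, outside a finite set, $N$ is a vector bundle with a flat connection.

Suppose that the rank of this bundle is positive. A punctured ball around $o'$ is simply connected, so there is a nonzero holomorphic function $u$ on it with $Pu=0$. By Hartogs' theorem, $u$ extends to $o'$. But $P-g(o')$ strictly increases the order of vanishing at $o'$, and $g(o')\ne0$. This is a contradiction.

By Kashiwara's theorem, $N$ is now a direct sum of simple modules $\delta_z$ supported at zeros $z$ of $\zeta$. Filter $\delta_z$ by the order of derivatives. If $z=o'$, then $P-g(o')$ lowers the degree. If $z\ne o,o'$, then $\eta^{d-1}$ raises the degree of each nonzero vector by exactly $d-1$, while $\zeta^d$ does not raise it and the other terms of $P$ raise it by at most $d-2$. In both cases $P$ is injective on $\delta_z$, so $\delta_z$ is not a quotient of $M$. This proves the claim.

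Let $S$ be the intersection of the kernels of all homomorphisms $M\to\delta$. Then $M/S\cong\delta^{\oplus w}$ by Lemma~\ref{l10}, and $S\ne0$ because $M$ is torsion free. By the claim, every nonzero submodule of $M$ contains $S$.
\end{proof}

\subsection{Proof of Theorems~\ref{t5} and~\ref{t1}}\label{s3.3}

Take
\begin{equation}\label{e6}
\zeta=y^2\p_x+\big(xy^3+x^2(x-1)^2\big)\p_y,\qquad\eta=y^2\p_y.
\end{equation}
To verify (a), we only need to exclude a curve tangent to $\zeta$. Such a curve is neither $y=0$ nor a vertical line. Along it, $v=y^3$ is therefore an algebraic function of $x$ satisfying $v'=3xv+3x^2(x-1)^2$. All solutions of this equation are entire, so $v$ is a polynomial. Then
\[
\big(ve^{-3x^2/2}\big)'=3x^2(x-1)^2e^{-3x^2/2}
\]
has integral zero over the real line, which is absurd. Theorem~\ref{t5} follows from Proposition~\ref{p11} with $X=\C^2$, $d=\ord P_0+3$, $\chi=(1-x)^d$, $g=1$ and $\Theta=0$.

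Given $Q$, take $F$ and $\kappa$ from Theorem~\ref{t4}, and define $M$ by \eqref{e5} using any data (a)--(d). Searching level by level, we find $\kappa-1$ linearly independent solutions of $Pv=0$ in $\delta$. They define a surjection $M\to\delta^{\oplus(\kappa-1)}$. Let $M_Q$ be its kernel. After clearing denominators in $P$, a presentation of $M_Q$ can be computed by Gr\"obner bases in $A_2$. Proposition~\ref{p11} gives
\begin{equation}\label{e7}
M_Q=S\ \text{ if $Q$ has no zero},\qquad M_Q/S\cong\delta\ \text{ otherwise}.
\end{equation}
This proves the first assertion of Theorem~\ref{t1}. The $A_n$-module $M_Q\otimes\C[x_3,\dots,x_n]$ is simple if and only if $M_Q$ is, so simplicity is undecidable for all $n\ge2$.

An isomorphism of finitely presented modules is witnessed by finitely many matrices satisfying finitely many equations. If the presentations are over $\Bbbk$, then by the Nullstellensatz such a witness exists over $\Bbbk$, and it can be found by search. An effective classification would thus allow us to enumerate the polynomials $Q$ without zeros. This completes the proof.

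\section{Oscillator realizations}\label{s4}

\subsection{A reduction lemma}\label{s4.1}

Fix $X,\zeta,\eta$ as in Subsection~\ref{s3.2}. Let $W$ be a smooth affine variety, and let $U(\g)\to D(W)$ be a homomorphism such that $D(W)\otimes_{U(\g)}L$ is simple or zero for every simple $\g$-module $L$. Let $\cB$ be a $(D(W),D(X))$-bimodule which is finitely generated on the left. Assume that the functor $\cB\otimes_{D(X)}-$ is exact, and that it kills neither $\delta$ nor any nonzero torsion free module.

These objects are defined over a finitely generated field $k_0$. Choose $\tau$ transcendental over $k_0$, and let $\Bbbk$ be the algebraic closure of $k_0(\tau)$.

\begin{lemma}\label{l12}
Let $\cC$ be a class of simple $\g$-modules. Suppose that, for every admissible $F$, the data {\rm(b)--(d)} can be chosen over $k_0$ so that
\[
\cB\otimes_{D(X)}S\cong D(W)\otimes_{U(\g)}L
\]
for some $L\in\cC$ defined over $\Bbbk$. Then $\cC$ has no effective classification.
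\end{lemma}

\begin{proof}
Suppose that we have a list for $\cC$. Given $Q$, search through all data (b)--(d) over $k_0$, all $L$ on the list, and all witnesses for an isomorphism $\cB\otimes M_Q\cong D(W)\otimes L$. If $Q$ has no zero, the search succeeds by \eqref{e7}. If $Q$ has a zero, then $\cB\otimes M_Q$ is neither simple nor zero, so the search fails. This enumerates the polynomials without zeros, a contradiction.
\end{proof}

\subsection{Restriction from a localization}\label{s4.2}

\begin{proposition}\label{p13}
Let $X\subset\C^2$ be a nonempty principal open set, $X'$ a smooth irreducible affine variety, and $A$ the image of a homomorphism $U(\g)\to D(X\times X')$. Assume that $A$ contains an invertible function $f=f_1\otimes f_2$ such that $A$ and $f^{-1}$ generate $D(X\times X')$. Let $V$ be a simple $D(X')$-module containing a vector $v\ne0$ with $f_2v=v$.

If a class of simple $\g$-modules contains all simple $\g$-modules of the form $M'\otimes V$, where $M'$ is a $D(X)$-module, then it has no effective classification.
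\end{proposition}

\begin{proof}
Put $W=X\times X'$. Since $\ad f$ is locally nilpotent, $D(W)$ is the Ore localization of $A$ at the powers of $f$. So Subsection~\ref{s4.1} applies with $\cB=D(X)\otimes V$. After an affine change of coordinates and a rescaling of $f_1$, we have $o,o'\in X$ and $f_1(o)=1$.

Take the data used for Theorem~\ref{t5}, except that now $g=f_1^{-m}$. Then $P=f_1^{-m}+P'$, where $P'$ does not depend on $m$. The $D(W)$-module $N=M\otimes V$ is generated by $e=1\otimes v$, and $e=-f^mP'e$. Choose $c$ such that $(\ad f)^i(P')f^{c-i}\in A$ for all $i$, and take $m>c$. For every $j\in\Z$,
\[
f^je=-\sum_{i\ge0}\binom{j+m}{i}(\ad f)^i(P')f^{j+m-i}e\in Af^{j+1}e.
\]
Thus the submodules $Af^je$ all coincide, and they equal their union $N$. In particular, $N$ has no nonzero $A$-quotient on which $f$ is locally nilpotent.

Let $N'$ be a nonzero $A$-submodule of $S\otimes V$. As $S\otimes V$ is simple over $D(W)$, the element $f$ is locally nilpotent on $(S\otimes V)/N'$. On $N/(S\otimes V)\cong(\delta\otimes V)^{\oplus w}$, the element $f-1$ is locally nilpotent. Generalized eigenspaces of $f$ are $A$-submodules, so $(S\otimes V)/N'$ is a direct summand of $N/N'$. Hence it is zero. Therefore $L=S\otimes V$ is a simple $\g$-module, and Lemma~\ref{l12} applies.
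\end{proof}

\subsection{Proof of Theorem~\ref{t2}}\label{s4.3}

By an {\em oscillator realization of rank $r$} we mean a homomorphism $U(\g)\to D(Y)$, where $Y=(\C^*)^a\times\C^{r-a}$, whose image generates $D(Y)$ together with the inverse of some invertible function in this image. If $r\ge2$, then Proposition~\ref{p13} applies: take for $X$ the product of two factors of $Y$, for $X'$ the product of the others, and for $V$ a simple module supported at a point. So it suffices to find such a realization for a quotient of $\g$. Note that ranks add under direct sums of Lie algebras.

The algebra $\sl_2$ has a realization of rank one on $\C^*$, given by $z$, $2z\p_z$ and $-z\p_z^2$. A simple Lie algebra $\g$ of rank at least two contains a Heisenberg subalgebra of dimension $2m+1\ge3$ whose centre is spanned by a highest root vector $E$. Let $\mathfrak a$ be its extension by the corresponding coroot. Joseph \cite{J} constructed a homomorphism
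\[
U(\g)\to U(\mathfrak a)[E^{-1}]\cong D(\C^*\times\C^m)
\]
which is the identity on $U(\mathfrak a)$. This proves (i) unless the Levi factor of $\g$ is $\sl_2$.

Let $\g=\sl_2\ltimes\mathfrak r$ with $\mathfrak r$ solvable. Suppose first that $\sl_2$ acts trivially on $\mathfrak r$. Then $\mathfrak r$ is not abelian, so it has a quotient with one dimensional derived algebra. Hence it maps onto a Heisenberg algebra or onto the non-abelian algebra of dimension two. Both have realizations of positive rank, and we are done.

Otherwise put $\mathfrak n=[\g,\mathfrak r]$. The $\g$-module $\mathfrak n/[\mathfrak n,\mathfrak n]$ has a simple quotient $V_j$, of dimension $j+1\ge2$, on which $\mathfrak r$ acts by scalars. In the corresponding quotient of $\mathfrak r$, the centralizer of $\sl_2$ is an abelian complement to $V_j$. So $\g$ maps onto $\sl_2\ltimes V_j$ or $\mathfrak{gl}_2\ltimes V_j$. Let $\mathfrak{gl}_2$ act by linear vector fields in $x_1,x_2$, and let $V_j$ act by multiplication by forms of degree $j$. In the coordinates $z=x_1^j$ and $y=x_2/x_1$ we obtain a homomorphism to $D(\C^*\times\C)$. Its image contains $z$, $zy$, $\p_y$ and $jz\p_z-2y\p_y$, so it is a realization of rank two. This proves (i).

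For (ii) we use the structure theorem for solvable algebraic Lie algebras \cite{BGR,Mc,Ta}. If $I$ is the primitive ideal attached to a coadjoint orbit of dimension $2r$, then $U(\g)/I$ becomes isomorphic to some $D((\C^*)^a\times\C^{r-a})$ after inverting one semi-invariant. All units of this algebra are functions, so we have a realization of rank $r$.

\section{Simple weight modules}\label{s5}

\subsection{Proof of Theorem~\ref{t3}(i)}\label{s5.1}

It suffices to treat $\g^{(l)}$. The dual of its radical is the space of binary forms of degree $2l\ge3$. A form with distinct roots has a closed three dimensional $SL_2$-orbit $Y$. Let the radical act by linear functions on $Y$, and let $\sl_2$ act by vector fields. This gives a surjection $U(\g^{(l)})\to D(Y)$.

The maximal torus $T\subset SL_2$ acts on $Y$ with finite stabilizers, so there is an affine geometric quotient. It is a unirational, hence rational, surface. Therefore, for a suitable $f\in\cO(Y)^T$, the open set $f\ne0$ is isomorphic to $X\times\C^*$, where $X\subset\C^2$ is a principal open set and $T$ acts only on the second factor. With $V=\cO(\C^*)$, all modules $M'\otimes V$ are weight modules. Proposition~\ref{p13} gives the result.

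\subsection{Two torus quotients}\label{s5.2}

For simple Lie algebras we work on a projective variety instead. Let $Y$ be one of the partial flag varieties
\[
\Big\{\sum_{i=1}^4x_iy_i=0\Big\}\subset\PP^3\times\PP^3\quad\text{of }SL_4,\qquad
\PP^5=\{(x_i:y_i)_{i=1,2,3}\}\quad\text{of }Sp_6.
\]
The adjoint torus $T$, of rank three, acts by $x_i\mapsto t_ix_i$ and $y_i\mapsto t_i^{-1}y_i$. Let $Y^\circ$ be the open set where some $x_iy_i$ is nonzero. Its complement is covered by the fixed loci of finitely many nontrivial one-parameter subgroups of $T$.

The products $x_iy_i$ define an affine morphism $\pi:Y^\circ\to\PP^2$ and an arrangement of four, respectively three, lines in general position.\footnote{In the first case $\PP^2$ is the plane in $\PP^3$ where the coordinates sum to zero.} Take one of the lines as the line at infinity, and let $u_1,\dots,u_q$ be affine equations of the others. Let $X\subset\C^2$ be the complement of all the lines. Choose coordinates so that $o,o'\in X$ and $u_i(o)=1$.

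For any two of the lines, let $U$ be the complement of the remaining ones. Over $U$, the map $\pi$ is the restriction of
\[
\C^2\times\C^2\times\C^*\to\C^2,\qquad(x_1,y_1,x_2,y_2,x_3)\mapsto(s_1,s_2)=(x_1y_1,x_2y_2),
\]
and $T\cong(\C^*)^3$ acts factor by factor. To see this, renumber the coordinates. In the first case put $x_4=y_4=1$ and solve for $y_3$. In the second, put $y_3=1$ and divide $y_1,y_2$ by $x_3$. In particular, $\pi^{-1}(X)\cong X\times T$.

Fix a complex weight $\lambda$ of $T$ which is non-integral on all nontrivial one-parameter subgroups. A $D(X)$-module $M'$ gives the $D(X\times T)$-module
\[
\widetilde M'=M'\otimes t^\lambda\cO(T),
\]
whose $\lambda$-weight space is $M'$. The $T$-invariant differential operators on $Y^\circ$ act on this space through a sheaf of algebras $\cA$ on $\PP^2$ which restricts to the sheaf of differential operators on $X$.

Call an operator {\em logarithmic} if it lies in the algebra generated by functions and by vector fields tangent to all the lines. On $U$, the sheaf $\cA$ is generated by the logarithmic operators and the images $\Delta_a$ of $\p_{x_a}\p_{y_a}$, $a=1,2$. The image $\theta_a$ of $y_a\p_{y_a}$ is $s_a\p_{s_a}$ plus a regular function, and
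\begin{equation}\label{e8}
s_a\Delta_a=\theta_a(\theta_a+\lambda_a),\qquad\Delta_as_a=(\theta_a+1)(\theta_a+1+\lambda_a),\qquad\lambda_a\notin\Z.
\end{equation}

\subsection{Extension across the lines}\label{s5.3}

Put $u=u_1\cdots u_q$, and choose $c_1,\dots,c_q$ linearly independent over $\Q$. By prescribing two $2$-jets, choose a polynomial $H$ of degree at least five such that
\[
\omega=\sum_ic_i\frac{\mathrm du_i}{u_i}+\mathrm dH
\]
vanishes to order at least two at $o$ and $o'$. Define $\zeta$ by $\iota_\zeta(\mathrm dx\wedge\mathrm dy)=u\omega$.

If $\zeta$ were tangent to a curve in $X$, then all residues of $\omega$ on that curve would vanish. All the $u_i$ would then be constant on the curve, which is impossible. So condition (a) holds with
\[
\eta=u\big(y^2+cx^2(x-1)^2\big)\p_x
\]
for a general constant $c$.

Let $e+1=q+\deg H-1$ be the degree of $\zeta$, and let $u_0$ denote a local equation of the line at infinity, with $u_0=1$ on $\C^2$. The fields $u_0^e\zeta$ and $u_0^e\eta$ are logarithmic. The field $u_0^e\zeta$ has only finitely many zeros on the lines. For the finite lines this holds because $c_i\ne0$. At infinity it holds because the Hamiltonian field of a nonzero form of positive degree is not radial.

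\begin{proposition}\label{p14}
For every admissible $F$, the data {\rm(b)--(d)} can be chosen so that the direct image of $S$ on $\PP^2$ contains a simple quasi-coherent $\cA$-submodule.
\end{proposition}

\begin{proof}
Put $r=\ord P_0$, $\chi=u^r(1-x)^{r+1}$ and $g=1$. For large $d$, the operator $u_0^{ed}(P-\Theta)$ is logarithmic everywhere.

Let $\cA_2\subset\cA$ be the image of the invariant operators of order at most two. Modulo logarithmic operators, this coherent sheaf is a direct sum of line bundles on the lines, locally generated by the $\Delta_a$. By Serre's theorems, for large $d$ it has a rational section $\Theta$ satisfying (c) such that, in each chart $U$,
\begin{equation}\label{e9}
P':=u_0^{ed}P=g_1\Delta_1+g_2\Delta_2+(\text{a logarithmic operator}).
\end{equation}
Here $g_a$ is regular, and we can arrange that its zeros on the line $s_a=0$ avoid the other lines and the zeros of $u_0^e\zeta$.

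We claim that $P'$ is injective on every $\cA$-module supported on the lines. The question is local, and it suffices to treat a module $N$ on which $s_1$ is locally nilpotent. Put $N_k=\ker s_1^k$. Logarithmic operators and $\Delta_2$ preserve each $N_k$. By the second identity in \eqref{e8}, the operator $(\theta_1+k)(\theta_1+k+\lambda_1)$ kills $N_k/N_{k-1}$. By the first, $s_1\Delta_1$ is therefore invertible on $N_k/N_{k-1}$. On this quotient $s_1P'$ acts as $g_1s_1\Delta_1$. So any $v\in N$ with $P'v=0$ is supported on the finite set $s_1=g_1=0$.

Localize at a point $z$ of this set, and put $\xi=s_2-s_2(z)$. The operator $P'$ has order $d$, and $(\ad\xi)^d(P')=\pm d!\,(u_0^e\zeta(\xi))^d$ is a unit at $z$. If $\xi^kv=0\ne\xi^{k-1}v$, then
\[
\xi^{k-1+d}P'v=\binom{k-1+d}{d}(\ad\xi)^d(P')\,\xi^{k-1}v\ne0.
\]
This proves the claim.

Let $\mathcal M$ be the $\cA$-submodule of the direct image of $M$ generated by the class of $1$. By the claim, even locally it has no nonzero quotient supported on the lines. Let $\mathcal S$ be the kernel of $\mathcal M\to\delta^{\oplus w}$. It agrees with $\mathcal M$ away from $o$, and it lies in the direct image of $S$. A nonzero submodule of $\mathcal S$ restricts to $S$ on $X$, so the quotient by it is supported on the lines and must vanish. Hence $\mathcal S$ is simple.
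\end{proof}

\subsection{Proof of Theorem~\ref{t3}(ii)}\label{s5.4}

Let $\mathcal L^\circ$ be the $D$-submodule generated by $\mathcal S\otimes t^\lambda$ in the direct image of $\widetilde S$ on $Y^\circ$. Its $\lambda$-weight space is $\mathcal S$. A nonzero submodule restricts to the simple module $\widetilde S$ on $X\times T$, and hence has a nonzero $\lambda$-weight space. So $\mathcal L^\circ$ is simple.

Its direct image $\mathcal L$ on $Y$ is also simple. Otherwise $\mathcal L$ would have a nonzero quotient supported on $Y\setminus Y^\circ$, and hence a nonzero subquotient supported on a component $Z$ of the fixed locus of a nontrivial one-parameter subgroup $\gamma$. On sections killed by the ideal of $Z$, the vector field of $\gamma$ acts, up to sign, by the sum of the weights of $\gamma$ on the normal bundle. This is an integer, contrary to the choice of $\lambda$.

Let $\g$ be simple of rank at least three, with flag variety $G/B$. Either $\g=\mathfrak{sp}_6$, or its root system has a closed subsystem of type $A_3$. So $G/B$ has a closed subvariety $Y'$, stable under the maximal torus, which is the full flag variety of $Sp_6$ or of $SL_4$.

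Pull $\mathcal L$ back along the fibration $Y'\to Y$, and push it forward to $G/B$. The fibration is locally trivial with connected fibres, so by Kashiwara's theorem the result is a simple $D$-module. By the Beilinson--Bernstein theorem \cite{BB}, its global sections form a simple $\g$-module $L$. All these constructions are equivariant for the maximal torus, whose Lie algebra acts by the differential of the torus action shifted by $\lambda$. Thus $L$ is a weight module.

Finally, fix an affine open $W\subset G/B$ such that $W\cap Y'$ lies over $X\times T$ and contains a point over $o$. Applying the same pull-back and push-forward to $\widetilde M'$ and taking sections over $W$ defines an exact functor $M'\mapsto\cB\otimes_{D(X)}M'$. It satisfies the assumptions of Subsection~\ref{s4.1}, and so does the homomorphism $U(\g)\to D(W)$, by \cite{BB}. We have $D(W)\otimes_{U(\g)}L\cong\cB\otimes S$. The choices in Proposition~\ref{p14} can be made over a field $k_0$ over which $\lambda,\zeta,\eta$, the lines and $W$ are defined, and then $L$ is defined over $\Bbbk$. Lemma~\ref{l12} completes the proof.

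\subsection{Remaining cases}\label{s5.5}

The transcendence of $\tau$ is used only for the upper bound in Lemma~\ref{l10}. We do not know whether Theorem~\ref{t1} remains true for presentations with algebraic coefficients. For weight modules over simple Lie algebras, Theorem~\ref{t3} and the classifications for $\sl_2$ and $\sl_3$ leave open exactly the types $B_2$ and $G_2$.

\end{document}
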